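\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGammaL}{P\Gamma L}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\fix}{fix}
\newcommand{\F}{\mathbb{F}}

\title[Base sizes of primitive groups]{Base sizes of primitive groups and the number of bases of minimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}
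\keywords{primitive group, base size, Pyber's conjecture, imprimitive linear group, minimum base problem}

\begin{document}

\begin{abstract}
We determine the base size of every finite primitive permutation group up to an absolute additive constant. For a primitive group $G$ of degree $n$, it is $\log\max\{|G|,\kappa^2\}/\log n+O(1)$, where $\kappa$ is the product of the orders of certain classical composition factors. The only exceptions are product actions of alternating groups on subsets, for which there is a separate formula. We also show that bases of minimal size are always plentiful. It follows that a base of minimal size for a primitive group can be found in randomised polynomial time, although this problem is NP-hard for general permutation groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a permutation group on a set of size $n\geq2$. A \textit{base} for $G$ is a tuple of points, not necessarily distinct, whose stabiliser in $G$ is trivial. We write $B_G(t)$ for the number of bases of length $t$, and $b(G)$ for the \textit{base size}, the least $t$ with $B_G(t)>0$. Since $G$ permutes its bases semiregularly,
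\begin{equation}\label{eq:trivial}
|G|\leq B_G(b(G))\leq n^{b(G)},
\end{equation}
so $b(G)\geq\log_n|G|$. Much of the work on bases of primitive groups asks how far this bound is from the truth. In this paper, we answer the question up to an absolute additive constant.

Two definitions are needed. A primitive group $G$ has \textit{subset type} if $A_m^\ell\leq G\leq S_m\wr S_\ell$ in the product action on $\ell$-tuples of $k$-subsets of $[m]:=\{1,\ldots,m\}$, where $m\geq5$, $\ell\geq1$ and $1\leq k<m/2$. Next, let $S$ be a component (a subnormal quasisimple subgroup) of a finite group $X$. We call $S$ \textit{self-dual} if $S/Z(S)$ is a classical group of dimension at least $9$ and either
\begin{itemize}
\item $S/Z(S)$ is symplectic, unitary or orthogonal, or
\item $S/Z(S)=\PSL_d(q)$, and $N_X(S)$ induces an automorphism outside $\PGammaL_d(q)$.
\end{itemize}
Let $\kappa(X)$ be the product of the numbers $|S/Z(S)|$ over the self-dual components $S$ of $X$.

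\begin{thm}\label{thm:main}
Let $G$ be a primitive permutation group of degree $n$. Let $X$ be a point stabiliser if $G$ is affine, and let $X:=G$ otherwise.
\begin{itemize}
\item[(i)] If $G$ does not have subset type, then
$$b(G)=\frac{\log\max\{|G|,\kappa(X)^2\}}{\log n}+O(1),$$
where the implied constant is absolute.
\item[(ii)] If $G$ has subset type, then $\tau-1\leq b(G)\leq\tau+3$, where
$$\tau:=\min\Big\{t:\sum_{g\in S_m}\sgn(g)\fix(g)^t\geq|G|^{1/\ell}\Big\}$$
and $\fix(g)$ is the number of $k$-subsets fixed by $g$.
\end{itemize}
\end{thm}

Thus, outside subset type, the trivial bound is correct up to an additive constant unless the self-dual components account for more than half of $\log|G|$. The affine case gives the following.

\begin{cor}\label{cor:linear}
If $V$ is a finite vector space and $H\leq\GL(V)$ is irreducible, then
$$b(H)=\frac{\log\max\{|H|,\kappa(H)^2\}}{\log|V|}+O(1).$$
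\end{cor}

Fawcett and Praeger \cite{FP} computed the base size of $\GL_d(q)\wr L$ for $L\leq S_\ell$; when $L=S_\ell$, it is $d+\log\ell/(d\log q)+O(1)$. By comparison, Corollary \ref{cor:linear} gives $\max\{d,\,d/2+\log\ell/(d\log q)\}+O(1)$ for $\Sp_d(q)\wr S_\ell$, so both terms in the maximum are needed.

Pyber \cite{Pyb} conjectured that $b(G)=O(\log_n|G|)$ for primitive $G$. Building on work that includes \cite{BS,Faw13,LS99,LS02,LS14}, Duyan, Halasi and Mar\'oti \cite{DHM} completed the proof. Halasi, Liebeck and Mar\'oti \cite{HLM} then showed that $b(G)\leq2\log_n|G|+24$ and that the factor $2$ cannot be lowered. This determines $b(G)$ only to within a factor of about $2$. Estimates with bounded error were known for almost simple groups \cite{dVR,HLM,LS99,MeS,MoS}, for groups of diagonal and twisted wreath type \cite{Faw13,Faw22}, and for imprimitive linear groups in which the group induced on a summand has bounded base size \cite{DHM}. Part (ii) of Theorem \ref{thm:main} follows quickly from \cite{dV,DHM,MeS} and is included for completeness. The new content of the theorem lies in the remaining affine groups and product actions.

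The main difficulty is an imprimitive linear group that is much smaller than the wreath product containing it. We deal with such a group by fixing a controlled number of vectors whose stabiliser merely permutes coordinates, and only then colouring the coordinates.

Our second result concerns bases of length exactly $b(G)$.

\begin{thm}\label{thm:count}
There is an absolute constant $C$ with the following property. Let $G$ be a primitive group of degree $n$, and let $b:=b(G)$.
\begin{itemize}
\item[(i)] If $G$ does not have subset type, then $B_G(b)\geq n^{b-C}$.
\item[(ii)] If $G$ has subset type and socle $E$, then $B_G(b)\geq n^{-C}B_E(b)$.
\end{itemize}
\end{thm}

Theorem \ref{thm:count} has an algorithmic application. Blaha \cite{Bla} proved that finding a base of minimal size is NP-hard, and that the greedy algorithm comes within a factor $O(\log\log n)$ of the minimum. Cameron \cite{Cam} conjectured that this factor is bounded for primitive groups (cf.\ \cite{dVR2,HR}). For these groups, a different algorithm attains the minimum itself.

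\begin{thm}\label{thm:algorithm}
There is a randomised polynomial-time algorithm which, given generators for a primitive group $G\leq S_n$, returns a base for $G$. With probability at least $1-2^{-n}$, this base has length $b(G)$.
\end{thm}

\begin{rem}
If $G$ does not have subset type and $\kappa(X)^2\leq|G|$, then randomness is unnecessary. Here $b(G)\leq\log_n|G|+c$ for an absolute constant $c$, so the first $j$ points of a base of length $b(G)$ form a tuple whose orbit has size at least $n^{j-c}$. There are at most $n^c$ such orbits, and representatives for them can be listed for $j=1,2,\ldots$ in turn.
\end{rem}

Our results depend on the classification of the finite simple groups through the theorems we quote. We have not computed the constants, and we make no claim that the algorithm is practical.

Section \ref{s:prelim} collects notation and known results. In Section \ref{s:span}, we study tuples of subspaces for classical groups. Section \ref{s:linear} treats irreducible linear groups and proves Corollary \ref{cor:linear}, Section \ref{s:primitive} proves Theorem \ref{thm:main}, and Section \ref{s:minimal} proves Theorems \ref{thm:count} and \ref{thm:algorithm}.

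\section{Preliminaries}\label{s:prelim}

All implied constants are absolute, and $\log$ has base $2$. Linear groups and modules are taken over a prime field $\F_p$ unless another field is named. Every finite simple group $T$ is $2$-generated, so $|\Aut(T)|\leq|T|^2$.

A colouring of $[\ell]$ is \textit{distinguishing} for $P\leq S_\ell$ if no non-identity element of $P$ preserves it. Let $D(P)$ be the least number of colours in such a colouring. If $H$ is a permutation group on $\Gamma$, where $|\Gamma|\geq2$, then $H\wr P$ always has its product action on $\Gamma^\ell$, of degree $n=|\Gamma|^\ell$. We write a $t$-tuple of points of $\Gamma^\ell$ as $(v_1,\ldots,v_\ell)$ with $v_j\in\Gamma^t$. When we write $G\leq H\wr P$, we understand that $G$ induces $P$ on the coordinates.

\begin{thm}\label{thm:known}
Let $H$ be a permutation group on $\Gamma$, and let $P\leq S_\ell$ be transitive.
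\begin{itemize}
\item[(i)] \cite[Theorem 2.13]{BC} $H\wr P$ has a base of length $t$ if and only if $B_H(t)\geq|H|D(P)$.
\item[(ii)] \cite{DHM} $D(P)\leq48|P|^{1/\ell}$.
\item[(iii)] \cite{HLM} If $H$ is primitive, then $b(H)\leq2\log|H|/\log|\Gamma|+24$.
\end{itemize}
\end{thm}

We use (iii) only to see that $b(H)=O(1)$ when $|H|\leq|\Gamma|^{O(1)}$. Clearly $B_H(t+1)\geq|\Gamma|B_H(t)$, so $B_H(b(H)+j)\geq|H||\Gamma|^j$. Hence (i) and (ii) give the following.

\begin{lemma}\label{lemma:wreath}
If $P$ is transitive, then $b(H\wr P)\leq b(H)+\log_n|P|+7$.
\end{lemma}

The next lemma turns one base into many.

\begin{lemma}\label{lemma:many}
Let $H_0\trianglelefteq H$ and $H_0^\ell\leq G\leq H\wr P$ with $P$ transitive, and let $(v_1,\ldots,v_\ell)$ be a base of length $t$ for $G$. Suppose that there are subgroups $K_j\leq H_{v_j}$, at most $u$ of them distinct, such that for each $j$ at least $A$ tuples $w\in\Gamma^t$ satisfy $H_w\leq K_j$. Then
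$$B_G(t)\geq\left(\frac{A}{96u|H:H_0|}\right)^{\ell}.$$
\end{lemma}

\begin{proof}
Let $M:=\lfloor A/(u|H|D(P))\rfloor$. If $M=0$, then the result follows from Theorem \ref{thm:known}(ii), since $B_G(t)\geq|G|\geq|H_0|^\ell|P|$.

Suppose that $M\geq1$. The tuples $w$ with $H_w\leq K_j$ meet at least $MuD(P)$ orbits of $H$. So to each pair $(K,c)$, with $K\in\{K_1,\ldots,K_\ell\}$ and $c\in[D(P)]$, we may assign $M$ tuples whose stabilisers lie in $K$, in such a way that all the assigned tuples lie in different $H$-orbits. There are at least $|P|$ distinguishing colourings $\chi:[\ell]\to[D(P)]$. Choose one, and for each $j$ choose a tuple $w_j$ assigned to $(K_j,\chi(j))$. An element of $G$ fixing $(w_1,\ldots,w_\ell)$ preserves $\chi$, so it lies in $K_1\times\cdots\times K_\ell$. It then fixes $(v_1,\ldots,v_\ell)$ and is trivial. We have found $|P|M^\ell$ bases in different $H_0^\ell$-orbits, so $B_G(t)\geq|H_0|^\ell|P|M^\ell$. Finally, $M\geq A/(96u|H||P|^{1/\ell})$.
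\end{proof}

Let $U$ have dimension $d\geq100$ over $F=\F_q$. We call $S\leq\GL_F(U)$ \textit{natural} in the following two cases.
\begin{itemize}
\item $S$ is $\SL(U)$, $\Sp(U)$, $\SU(U)$ or $\Omega(U)$, where any associated sesquilinear form is non-degenerate.
\item $S=A_m$, $q=p$, and $U$ is the fully deleted permutation module, so $d\in\{m-1,m-2\}$.
\end{itemize}
We write $T:=S/Z(S)$, and recall some standard facts (cf.\ \cite[Chapter 2 and \S5.3]{KL}). The $\F_pS$-module $U$ is irreducible with endomorphism ring $F$. The group $T$ determines the linear group $S$, and $|\Out(T)|\leq q^d$. We have $|T|=q^{d^2+O(d)}$ for $S=\SL(U)$, and $|T|=q^{d^2/2+O(d)}$ for the other classical groups. Every automorphism of $T$ is induced by a semilinear similarity of $U$, or by an element of $S_m$, except that for $S=\SL(U)$ one may also compose with the inverse-transpose map. The $\F_pS$-modules $U$ and $U^*$ are isomorphic unless $S=\SL(U)$. In that case they are interchanged precisely by the automorphisms outside $\PGammaL_d(q)$.

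Two epimorphisms from a perfect group onto $S$ that agree modulo $Z(S)$ are equal. Hence:
\begin{itemize}
\item[(N)] if a quasisimple group induces a natural group on each of two modules, then these modules are isomorphic or dual to each other.
\end{itemize}

\begin{thm}[\cite{LL}]\label{thm:LL}
Let $S\leq\GL(U)$ be quasisimple and irreducible, and regard $U$ as a space over $\End_S(U)$. Then either $b(S)\leq6$, or $S$ is a classical group on its natural module, or $S$ is an alternating group on its fully deleted permutation module. In particular, $S$ is natural if $|S|>|U|^{100}$.
\end{thm}

\begin{lemma}\label{lemma:tensor}
Let $E$ be a central product of quasisimple groups $S_1,\ldots,S_r$, and let $M$ be an irreducible $E$-module on which every $S_i$ is non-trivial. Then $r\leq\log\dim M$ and, after reordering, $\prod_{i\geq2}|S_i/Z(S_i)|\leq|M|$.
\end{lemma}

\begin{proof}
Over $F:=\End_E(M)$, the module $M$ is a tensor product of absolutely irreducible $FS_i$-modules, say of dimensions $d_1\geq\cdots\geq d_r\geq2$. Now $|S_i/Z(S_i)|\leq|F|^{d_i^2}$, and $\sum_{i\geq2}d_i^2\leq d_1\sum_{i\geq2}d_i\leq d_1\cdots d_r$.
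\end{proof}

The following is a form of the structure theorem of Liebeck and Shalev \cite{LS02,LS14}. We include a short proof.

\begin{lemma}\label{lemma:primlin}
Let $X\leq\GL(V)$ be irreducible and primitive. Then either $b(X)=O(1)$, or $X$ has a normal subgroup $S$ that is natural on a module $U$, where $V\cong U^e$ and $|T|>|V|^{100}$. In the latter case $e\leq d/100$ and $|X:S|<|T|$.
\end{lemma}

\begin{proof}
Let $\delta:=\dim V$. Normal subgroups of $X$ are homogeneous on $V$. Thus a maximal abelian normal subgroup $A$ of $X$ spans a field, and $X_0:=C_X(A)$ has index at most $\delta$. Let $R$ be the Fitting subgroup of $X_0$, a $p'$-group. Its characteristic abelian subgroups lie in $A$, so $R$ has class at most $2$ and centre $A$. Its absolutely irreducible constituents are faithful on $A$ and therefore have degree $|R:A|^{1/2}$. Hence $|R:A|\leq\delta^2$, and $R$ has at most $\delta^{2+4\log\delta}$ automorphisms that are trivial on $A$.

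Let $E$ be the product of the components $S_1,\ldots,S_r$ of $X$, ordered as in Lemma \ref{lemma:tensor}. Let $T:=S_1/Z(S_1)$, with $T:=1$ if $r=0$. Since $C_{X_0}(RE)=A$,
$$|X|\leq\delta\cdot|A|\cdot\delta^{2+4\log\delta}\cdot r!\,|T|^2|V|^2\leq|T|^2|V|^{O(1)}.$$
If $|T|\leq|V|^{100}$, then Theorem \ref{thm:known}(iii), applied to $V:X$, gives $b(X)=O(1)$. Otherwise $S:=S_1$ is not conjugate to another component, so it is normal, and it is natural by Theorem \ref{thm:LL}. Finally, $q^{100de}<|T|\leq q^{d^2}$ and $|X:S|\leq|\GL_e(q)||\Out(T)|\leq|V|^2$.
\end{proof}

\section{Spanning tuples of subspaces}\label{s:span}

We start with a familiar type of construction (cf.\ \cite{HLM}).

\begin{lemma}\label{lemma:scalar}
Let $\dim_FU=d\geq2k$. There are $\lfloor d/k\rfloor+6$ subspaces of dimension $k$ such that every invertible semilinear map fixing each of them is a scalar.
\end{lemma}

\begin{proof}
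Write $U=X_0\oplus X_1\oplus\cdots\oplus X_h$, where $\dim X_0<k$ and $X_i=F^k$ for $i\geq1$. Take $X_1,\ldots,X_h$, the diagonal in their sum, and the graphs of three maps $X_1\to X_2$ that generate the ring $M_k(F)$. A map $g$ fixing these acts in the same way on $X_1,\ldots,X_h$ and commutes there with $M_k(F)$, so it is a scalar on their sum. Now add a $k$-space $X'$ with $X_0\leq X'\leq X_0\oplus X_1$, and the graph of an isomorphism $X'\to X_2$. If $g$ fixes these too, then it is the same scalar on $X'$.
\end{proof}

\begin{lemma}\label{lemma:frame}
Let $S$ be natural, and let $W$ be a direct sum of copies of $U$ and $U^*$ in which $U$ has multiplicity $a\geq1$. There are $f\leq d/a+9$ vectors whose stabiliser in $N_{\GL(W)}(S)$ centralises $S$. If $S$ is $\SL(U)$ or $A_m$, then we may also arrange that $f\leq\log|T|/\log|U^a|+O(1)$.
\end{lemma}

\begin{proof}
We choose non-zero vectors in the homogeneous component $U^a$, so their stabiliser preserves $U^a$. Its elements act there as $gh$, where $g$ is a semilinear map of $U$ acting diagonally and $h\in\GL_a(F)$ centralises $S$. If $gh$ fixes a vector of $U^a$, then $g$ fixes the span of its entries. For classical $S$, both claims now follow from Lemma \ref{lemma:scalar} with $k=\min\{a,\lfloor d/2\rfloor\}$.

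Let $S=A_m$, so that we may take $g\in S_m$. View $U^a$ as the functions $[m]\to\F_p^a$ with sum zero, modulo the constant ones. Let $c:=\min\{a,\lceil\log_pm\rceil\}\leq m/10$, and let $w_1,\ldots,w_c$ be a basis of a subspace $W_0$ of $\F_p^a$. Writing $e_i$ for the indicator function of $i$, take
$$(e_1-e_m)w_1,\qquad(e_{m-1}-e_m)w_1,\qquad\sum_{i=1}^c(e_i-e_m)w_i,\qquad\sum_{i=1}^c(e_{i+1}-e_m)w_i.$$
These functions have support smaller than $m/2$, so if $gh$ fixes them modulo constants, then it fixes them exactly. The first two show that $g$ fixes $1$ and $m$. By the third, if $g$ fixes $i\leq c$, then $h$ fixes $w_i$. By the fourth, $g$ then fixes $i+1$. Thus $h$ is trivial on $W_0$.

Now add $t:=\lceil\log_pm/c\rceil$ vectors which together form a function $[m]\to W_0^t$ that has sum zero and is injective on $[m-1]$. If $gh$ fixes it modulo a constant, then evaluation at $m$ shows that the constant is zero, so $g=1$. We have used at most $\log_pm/a+5$ vectors, and both bounds follow since $|T|\geq(m/4)^m$.
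\end{proof}

For the rest of this section, $S$ is a natural classical group and $1\leq k\leq d/100$. We treat two cases together.

In the \textit{form case}, $S\neq\SL(U)$. Put $\epsilon:=1$ and $\widetilde U:=U$. Let $\Lambda$ be an isometry class of $k$-subspaces, and call a semilinear similarity of $U$ a \textit{symmetry}.

In the \textit{linear case}, $S=\SL(U)$. Put $\epsilon:=2$ and $\widetilde U:=U\oplus U^*$. Here every space is understood to be a direct sum of two spaces of equal dimension, which we call its dimension. A form is a pairing between the two summands. Subspaces, spans, linear maps and scalars are taken in each summand separately. Let $\Lambda$ be the set of $k$-subspaces of $\widetilde U$ on which the pairing is zero, or the set on which it is perfect. A \textit{symmetry} is a semilinear similarity that fixes or interchanges $U$ and $U^*$.

In both cases $|\Lambda|=q^{\epsilon kd+O(k^2)}$. Moreover, a $j$-dimensional space with a possibly degenerate form embeds isometrically in a sum of $j$ hyperbolic planes, and hence in every non-degenerate space of dimension at least $2j+2$.

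\begin{lemma}\label{lemma:rigid}
Suppose that $d-5\leq tk\leq2d$, and let $Z\leq\widetilde U$ have dimension $\min\{d,tk\}$. There are at least $q^{\epsilon kdt-O(kd)}$ tuples $(X_1,\ldots,X_t)\in\Lambda^t$ spanning $Z$ such that every symmetry fixing each $X_j$ is a scalar on $Z$.
\end{lemma}

\begin{proof}
The direct sum of two copies of a member of $\Lambda$ can be made non-degenerate by pairing their radicals perfectly. Since $Z$ has a non-degenerate subspace of dimension at least $d-10$, we may therefore write $Z=Z_0\perp Z_1$, where $Z_0=X_1\oplus\cdots\oplus X_4$ is non-degenerate and each $X_j\in\Lambda$. A symmetry $g$ fixing $X_1,\ldots,X_4$ commutes with the orthogonal projection $\pi$ onto $Z_0$.

Lemma \ref{lemma:scalar} gives $k$-subspaces $A_5,\ldots,A_c$ of $Z_0$, with $c\leq15$, such that $g$ is a scalar on $Z_0$ if it fixes them all. In the linear case, we apply the lemma to the first summand and choose the second summands arbitrarily. We then add a subspace that differs from $A_5$ only in its second summand, which prevents $g$ from interchanging $U$ and $U^*$.

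For $5\leq j\leq c$, give $A_j$ the form whose sum with the form inherited from $Z_0$ has the type of $\Lambda$. Embed the orthogonal sum of these spaces isometrically in $Z_1$, by maps $\phi_j:A_j\to Z_1$, and let $X_j$ be the graph of $\phi_j$. Then $X_j\in\Lambda$ and $\pi(X_j)=A_j$, and $X_1,\ldots,X_c$ are independent.

For $c<j\leq t$, choose any linear map $\phi_j$ from a fixed $k$-dimensional space to $Z_1$. As $\dim Z_0\geq2k+2$, there is an injective map $\psi_j$ from this space to $Z_0$ such that the image $X_j$ of $\psi_j+\phi_j$ lies in $\Lambda$. If $g$ fixes every $X_j$, then it is a scalar on $Z_0$. It is the same scalar on every $X_j$, since $\pi$ is injective on $X_j$.

The $X_j$ span $Z$ if the images of $\phi_{c+1},\ldots,\phi_t$ span a certain quotient of $Z_1$, of dimension at most $(t-c)k$. This holds for a proportion at least $\prod_{i\geq1}(1-q^{-i})^{\epsilon}>1/16$ of the $q^{\epsilon k(t-c)\dim Z_1}$ choices. Each tuple arises from at most $q^{\epsilon k^2t}$ choices. The result follows, since $\dim Z_1\geq d-9k$ and $tk\leq2d$.
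\end{proof}

We call a permutation group $H$ on $\Gamma$ \textit{polar} in the following cases.
\begin{itemize}
\item[(P1)] $\Gamma=\Lambda$ and $T\leq H\leq\Aut(T)$.
\item[(P2)] $\Gamma=\widetilde U^k$ and $H=N_{\GL(\Gamma)}(S)$.
\item[(P3)] $S=\Sp(U)$ with $q$ even, $k=1$, $\Gamma$ is an $S$-orbit of quadratic forms that polarise to the given alternating form, and $T\leq H\leq\Aut(T)$.
\end{itemize}
Let $H_0$ be the image of $S$ in $H$. In each case
\begin{equation}\label{eq:polar}
|\Gamma|=q^{\epsilon kd+O(k^2)},\qquad|H:H_0|\leq|\Gamma|^{O(1)},\qquad\frac dk=\frac{2\log|T|}{\log|\Gamma|}+O(1).
\end{equation}
A \textit{polar product} is a group $G$ with $H_0^\ell\leq G\leq H\wr P$, where $H$ is polar and $P$ is transitive.

\begin{prop}\label{prop:polar}
Let $G$ be a polar product of degree $n$, and let $b:=b(G)$. Then
$$b=\max\{\log_n|G|,\,2\log_n|T|^\ell\}+O(1)\qquad\text{and}\qquad B_G(b)\geq n^{b-O(1)}.$$
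\end{prop}

\begin{proof}
Let $v\in\Gamma^t$. For $Z\leq\widetilde U$, define $\Gamma_Z\subseteq\Gamma$ as follows. In (P1), it consists of the members of $\Lambda$ contained in $Z$. In (P2), it is $Z^k$. In (P3), let $Q$ be the first entry of $v$ and equip $U$ with $Q$. Each member of $\Gamma$ is then $Q+(\,\cdot\,,u)^2$ for a unique $u\in U$, and $\Gamma_Z$ consists of those with $u\in Z$. Put $t':=t-1$ in (P3) and $t':=t$ otherwise. The entries of $v$ lie in $\Gamma_Z$ for some $Z$ of dimension $\min\{d,t'k\}$. Let $K_Z\leq H_v$ be the pointwise stabiliser of $\Gamma_Z$.

Suppose that $t'k\leq d-6$. In the form case $Z^\perp$ contains a totally singular $2$-space, so a long root element fixes $Z$ pointwise. In the linear case a transvection does so. Hence $v$ is not a base for $H_0$. In particular, $b\geq(d-5)/k$.

Suppose instead that $d-5\leq t'k\leq2d$. We claim that at least $|\Gamma|^{t-O(1)}$ tuples $w\in\Gamma^t$ satisfy $H_w\leq K_Z$. In (P1), this is Lemma \ref{lemma:rigid}. In (P2), take a tuple from that lemma, for any choice of $\Lambda$, and replace each $X_j$ by a basis. An element fixing $w$ has the form $gh$, where the symmetry $g$ fixes every $X_j$ and $h\in\GL_k(F)^\epsilon$. It therefore acts on $Z^k$ as an element of $\GL_k(F)^\epsilon$ that fixes a basis of $X_1$, and so trivially. In (P3), apply the lemma to obtain $t-1$ singular points $\langle u_j\rangle$ for $Q$, and let $w$ consist of $Q$ and the forms $Q+(\,\cdot\,,u_j)^2$. These lie in $\Gamma$, being images of $Q$ under symplectic transvections. An element fixing $w$ fixes $Q$ and every $u_j$, so it is trivial on $Z$. This proves the claim.

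Taking $t=\lceil d/k\rceil+1$ gives $K_Z=1$. Thus $B_H(t)\geq|\Gamma|^{t-O(1)}$ for this $t$, and hence for all larger $t$. Since $|H|D(P)\leq48|H:H_0||G|^{1/\ell}$, Theorem \ref{thm:known}(i) yields
\begin{equation}\label{eq:upper}
b\leq\max\{\lceil d/k\rceil+1,\ \log_n|G|+O(1)\}.
\end{equation}
The first assertion now follows from (\ref{eq:trivial}) and (\ref{eq:polar}).

If $b>2d/k$, then the second assertion follows from (\ref{eq:trivial}) and (\ref{eq:upper}). Otherwise, let $(v_1,\ldots,v_\ell)$ be a base of length $b$. Each $v_j$ is a base for $H_0$, so the claim applies to it, with a subspace $Z$ of codimension at most $5$. There are only $q^{O(d)}$ choices for $Z$ and $Q$. Now apply Lemma \ref{lemma:many} with $u=|\Gamma|^{O(1)}$ and $A=|\Gamma|^{b-O(1)}$.
\end{proof}

\section{Base sizes of irreducible linear groups}\label{s:linear}

In this section, $H\leq\GL(V)$ is irreducible and $n:=|V|$. We begin with the lower bound.

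\begin{lemma}\label{lemma:lower}
If $E$ is the product of the self-dual components of $H$, then $b(E)\geq2\log_n\kappa(H)-O(1)$.
\end{lemma}

\begin{proof}
Assume that $E\neq1$. For each self-dual component $S$, let $\rho_S:=\log|S/Z(S)|/\log|[V,S]|$, and let $\rho$ be the largest of these numbers. Write $V$ as a direct sum of irreducible $E$-modules $M$. Then $[V,S]$ is the sum of those $M$ on which $S$ is non-trivial, so Lemma \ref{lemma:tensor} gives
$$\log\kappa(H)=\sum_M\log|M|\sum_{S:\,[M,S]\neq0}\rho_S\leq(\rho+1)\log n.$$
Choose $S$ with $\rho_S=\rho$. We may assume that $\rho>100$. By Theorem \ref{thm:LL} and (N), the group $S$ is natural and $[V,S]$ is a sum of at most $d/100$ copies of $U$ and $U^*$. If $S=\SL(U)$, then $U$ and $U^*$ occur equally often, because $S$ is self-dual. Thus $[V,S]\cong\widetilde U^k$ with $k\leq d/100$. As $V=[V,S]\oplus C_V(S)$, Proposition \ref{prop:polar} with $\ell=1$ gives $b(E)\geq b(S)\geq2\rho-O(1)$.
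\end{proof}

The upper bound is a consequence of the following dichotomy.

\begin{prop}\label{prop:affine}
Either $b(H)\leq\log_n|H|+O(1)$, or $H$ is a polar product of type \textup{(P2)} in which the copies of $H_0$ are self-dual components.
\end{prop}

Choose an $H$-invariant decomposition $V=V_1\oplus\cdots\oplus V_\ell$ with $\ell\geq1$ maximal. Let $P$ be the transitive group induced on $[\ell]$, and let $N$ be the kernel of this action. The stabiliser $H_i$ of $i$ induces an irreducible primitive group $X_i$ on $V_i$. If $b(X_1)=O(1)$, then Proposition \ref{prop:affine} follows from Lemma \ref{lemma:wreath}. We therefore assume that $X_1$ has a normal subgroup $S_1\cong S$ as in Lemma \ref{lemma:primlin}. Let $S_i\trianglelefteq X_i$ be its conjugates, and let $T_i:=S_i/Z(S_i)$. Then $H$ normalises $\mathbf S:=S_1\times\cdots\times S_\ell\leq\GL(V)$, although it need not contain it.

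We call $K\leq H$ \textit{flat} if the stabiliser $K_i$ centralises $S_i$ for every $i$. The group $H_i$ induces an almost simple group of automorphisms of $S_i$. Hence, if $K\trianglelefteq H$ is not flat, then $K_i$ induces all inner automorphisms of $S_i$.

\begin{lemma}\label{lemma:flat}
If $K\leq H$ is flat, then $b(K)\leq\log_n|P|+8$.
\end{lemma}

\begin{proof}
Since $V_i\cong U^e$ with $e\leq d$, some vector $v_i$ generates $V_i$ as an $S_i$-module. Let $K'$ be the stabiliser of $v_1+\cdots+v_\ell$ in $K$. Then $K'_i$ is trivial on $V_i$, so all elements of $K'$ that map $i$ to $j$ induce the same map $V_i\to V_j$. Use these maps to identify the summands in each $K'$-orbit. Then $K'$ becomes a subgroup of $P$ acting on $V_1^\ell$ by permuting coordinates, and Lemma \ref{lemma:wreath} applies to $1\wr P$.
\end{proof}

We use diagonal subgroups of $\mathbf S$, as in the analysis of induced modules in \cite{DHM,HLM}. A \textit{linking} is a partition $I_1,\ldots,I_r$ of $[\ell]$, together with full diagonal subgroups $\widehat T_j\leq\prod_{i\in I_j}T_i$ that are permuted by $H$. Given a linking, let $W_j:=\bigoplus_{i\in I_j}V_i$, and let $\widehat S_j$ be the derived subgroup of the preimage of $\widehat T_j$ in $\prod_{i\in I_j}S_i$. By (N), we have $\widehat S_j\cong S$, and $W_j$ is a sum of $e\ell/r$ copies of $U$ and $U^*$.

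The stabiliser of $W_j$ in $H$ is irreducible on $W_j$ and normalises $\widehat S_j$. So, after interchanging $U$ and $U^*$ if necessary, one of the following holds.
\begin{itemize}
\item $W_j\cong U^a$.
\item $S=\SL(U)$, $W_j\cong U^a\oplus(U^*)^a$, and an element of $H$ interchanges the two summands.
\end{itemize}
In both cases $a\geq\ell/2r$. Apply Lemma \ref{lemma:frame} in each $W_j$ and add the resulting $f$-tuples together. An element of $H$ that fixes these $f$ vectors and some $i\in I_j$ centralises $\widehat S_j$, and hence $S_i$. The stabiliser of these vectors is therefore flat, so
\begin{equation}\label{eq:linking}
b(H)\leq f+\log_n|P|+8.
\end{equation}

When no linking is available, we use the following lemma instead.

\begin{lemma}\label{lemma:semisimple}
Let $Y$ be a permutation group on $\Delta$ with a transitive normal subgroup $M=R_1\times\cdots\times R_s$, where each $R_j$ is isomorphic to a non-abelian simple group $R$. Then either $D(Y)=O(1)$, or $M$ is the alternating group on $\Delta$.
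\end{lemma}

\begin{proof}
Let $\delta:=|\Delta|$, and let $\mu$ be the least degree of a faithful action of $R$. The centraliser of a transitive group is semiregular, so $|Y|\leq\delta\,s!\,|R|^{2s}$. A minimal transitive subproduct of $M$ has at most $\log\delta$ factors, since each factor at least doubles the orbit length. The remaining factors generate a semiregular group. Hence $s\leq2\log\delta$.

Suppose that $s\geq2$. If $R_2$ moves an orbit of $R_1$, then $\delta\geq\mu^2$. Otherwise $R_2$ is semiregular on such an orbit, and $|R|\leq\delta$. In either case $\log|R|\leq\sqrt\delta\log\delta$.

Suppose that $s=1$. If $R$ is not alternating, then $|R|<4^\mu$ by \cite{PS}. If $R=A_\mu$ with $\mu\geq9$, then either the action is the natural one or $\delta\geq\binom\mu2$, by \cite[Theorem 5.2A]{DM}.

Thus $\log|Y|=O(\delta)$ apart from the stated exception, and Theorem \ref{thm:known}(ii) applies.
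\end{proof}

\begin{lemma}\label{lemma:Nflat}
If $N$ is flat, then $b(H)\leq\log_n|P|+O(1)$.
\end{lemma}

\begin{proof}
Let $K$ be maximal among the flat normal subgroups of $H$ containing $N$, and let $\Sigma$ be the set of $K$-orbits on $[\ell]$. For $\sigma\in\Sigma$, let $S_\sigma$ be the centraliser of $K$ in $\prod_{i\in\sigma}S_i$. Since $K$ is flat, $S_\sigma$ projects isomorphically onto $S_i$ for each $i\in\sigma$. The groups $S_\sigma$ are permuted by $H$.

As $H$ is not flat, we may choose a minimal normal subgroup $L/K$ of $H/K$. Then $L$ is not flat, so $L_\sigma/K$ induces all inner automorphisms of $S_\sigma$. In particular, $L/K=R_1\times\cdots\times R_r$, where the $R_j$ are non-abelian simple groups permuted transitively by $H$. Let $\Delta$ be the $L$-orbit of $\sigma$ in $\Sigma$, and let $L_{(\Delta)}$ be the kernel of $L$ on $\Delta$. There are two cases, and which one occurs does not depend on $\sigma$.

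Suppose first that $L_{(\Delta)}$ does not centralise $S_\sigma$. The group $L_{(\Delta)}/K$ is a product of some of the $R_j$, and its image in $\Aut(S_\sigma)$ is normal in an almost simple group. So exactly one of its factors, say $R_{j(\sigma)}$, acts non-trivially, and this factor induces the inner automorphism group. The map $\sigma\mapsto j(\sigma)$ is $H$-equivariant. Let $I_j$ be the union of the $\sigma$ with $j(\sigma)=j$. We have identified $T_i$ with $R_j$ for every $i\in I_j$, and these identifications define a linking.

Since $N\leq K$, the group $T^r$ is a section of $P$. Every prime divides $\ell!$ to a power less than $\ell$, whereas some prime divides $|T|$ to a power at least $d/3$ (take $p$ for classical $S$, and $2$ for $A_m$). Hence $\ell/r\geq d/3$, so $a\geq d/6$ and $f\leq15$. The result follows from (\ref{eq:linking}).

Suppose now that $L_{(\Delta)}$ centralises $S_\sigma$. Let $H_{(\Delta)}$ be the pointwise stabiliser of $\Delta$ in $H$. Since $[H_{(\Delta)},L]\leq L_{(\Delta)}$, the automorphisms of $S_\sigma$ induced by $H_{(\Delta)}$ commute with all inner ones, and so are trivial. Let $Y$ be the group induced on $\Delta$ by its setwise stabiliser in $H$. Give each $L$-orbit on $\Sigma$ a distinguishing colouring for its induced group, using $D(Y)$ colours, and give each $i\in[\ell]$ the colour of its $K$-orbit. An element of $H$ that preserves this colouring and fixes $i\in\sigma$ lies in $H_{(\Delta)}$. Thus the stabiliser of the colouring is flat.

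We record this colouring by vectors. Suppose that $X_1$ has at least $D(Y)$ orbits on $V_1^t$. Transport these orbits to each $V_i^t$ using $H$, assign a different orbit to each colour, and choose a tuple in $V_i^t$ according to the colour of $i$. The sum of these tuples has a flat stabiliser. By Lemma \ref{lemma:flat}, it remains to show that we can take $t=O(1)$.

There are at least $2^t$ orbits, so by Lemma \ref{lemma:semisimple} we may assume that $L$ induces the alternating group on $\Delta$. Since $L_\sigma/L_{(\Delta)}$ induces an almost simple group with socle $T$ on $S_\sigma$, we have $S=A_m$ and $D(Y)\leq|\Delta|=m+1$. Here $X_1\leq S_m\times\GL_e(p)$. Fix $0\neq w\in\F_p^e$. In the notation of Lemma \ref{lemma:frame}, the functions $\sum_{i=1}^j(e_{2i-1}-e_{2i})w$ with $1\leq j<m/4$ lie in different $X_1$-orbits, since the most frequent value of such a function occurs $m-2j$ times. As $(m/4-1)^2\geq m+1$, we can take $t=2$.
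\end{proof}

\begin{proof}[Proof of Proposition $\ref{prop:affine}$]
By Lemma \ref{lemma:Nflat}, we may assume that $N$ is not flat, so $T$ is a section of $N$. The group $N/(N\cap\mathbf S)$ embeds in $\prod X_i/S_i$, and $|X_i/S_i|<|T|$. Hence $N\cap\mathbf S$ is not central in $\mathbf S$. Being normal in $H$, it projects onto every $S_i$. By Scott's lemma, its image in $\prod T_i$ is a direct product of $r$ full diagonal subgroups with disjoint supports. These form a linking, and $\widehat S_1\times\cdots\times\widehat S_r=(N\cap\mathbf S)'$. Thus the $\widehat S_j$ are components of $H$, and $|H|\geq|T|^r|P|$.

If $a>d/100$, then $f=O(1)$. If $W_1\cong U^a$ and $S$ is $\SL(U)$ or $A_m$, then $f\leq\log_n|T|^r+O(1)$. In both cases (\ref{eq:linking}) gives $b(H)\leq\log_n|H|+O(1)$. Otherwise $W_1\cong\widetilde U^a$ with $a\leq d/100$, the $\widehat S_j$ are self-dual, and $H$ is a polar product with respect to $V=W_1\oplus\cdots\oplus W_r$.
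\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:linear}$]
Over $\F_p$, the lower bound follows from (\ref{eq:trivial}) and Lemma \ref{lemma:lower}, and the upper bound from Propositions \ref{prop:affine} and \ref{prop:polar}. If $H$ is irreducible over $\F_q$, then $H^+:=H\F_q^*$ is irreducible over $\F_p$. It has the same components as $H$, with $\kappa(H^+)=\kappa(H)$ and $|H^+|\leq n|H|$. Since $b(E)\leq b(H)\leq b(H^+)$, the same bounds hold for $H$.
\end{proof}

\section{Base sizes of primitive groups}\label{s:primitive}

Let $G$ be a primitive group of degree $n$ that is not affine. Its components are the simple factors of its socle, all isomorphic to some $T$. By the O'Nan--Scott theorem \cite{LPS}, we have $G\leq H\wr P$, where $P$ is transitive of degree $\ell\geq1$ and one of the following holds.
\begin{itemize}
\item[(a)] $H=T^k.(\Out(T)\times S_k)$ in its diagonal action on a set $\Gamma$ of size $|T|^{k-1}$, where $k\geq2$. The socle of $G$ has order at most $n^2$. If $k\geq3$, then it is $T^{k\ell}$, and $G$ permutes its factors transitively.
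\item[(b)] $H$ is a primitive almost simple group on $\Gamma$ with socle $T$. It is the group induced by the stabiliser of a coordinate in $G$, and $G$ has socle $T^\ell$.
\end{itemize}
Twisted wreath products and groups with two minimal normal subgroups fall under (a) with $k=2$.

\begin{lemma}\label{lemma:diagonal}
In case \textup{(a)}, $b(G)\leq\log_n|G|+O(1)$.
\end{lemma}

\begin{proof}
If $k=2$, then $|H|\leq2|\Gamma|^3$, so Theorem \ref{thm:known}(iii) and Lemma \ref{lemma:wreath} apply. Let $k\geq3$, and view $\Gamma$ as $T^k$ modulo left multiplication by the diagonal. If $T=\langle x,y\rangle$, then the stabiliser in $H$ of $[1,1,\ldots,1]$, $[x,1,\ldots,1]$ and $[y,1,\ldots,1]$ is the group $S_{k-1}$ permuting the last $k-1$ positions. The stabiliser $G^*$ in $G$ of the three corresponding constant points of $\Gamma^\ell$ therefore lies in $S_{k-1}\wr S_\ell$. Normalising first entries to $1$, we see that $G^*$ acts on $\Gamma^\ell=T^{(k-1)\ell}$ by permuting positions.

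Let $Q$ be the transitive group induced by $G$ on the $k\ell$ simple factors, and note that $G^*$ embeds in $Q$. Let $D:=D(Q)$, and let $(c_1,\ldots,c_\ell)$ be a distinguishing colouring for $Q$, with $c_j\in[D]^k$. Put $D':=\lceil3D^{k/(k-1)}\rceil$. We construct a map $\phi:[D]^k\to[D']^{k-1}$ such that, for $\pi\in S_{k-1}$,
$$\phi(c)^\pi=\phi(c')\quad\text{implies}\quad c^\pi=c'.$$
If $D\leq k$, keep the last $k-1$ colours of $c$ and mark $c(1)-1$ of these positions. This uses $2D$ colours. If $D>k$, then the number of $S_{k-1}$-orbits on $[D]^k$ is
$$D\binom{D+k-2}{k-1}\leq\frac{2^{k-1}D^k}{(k-1)!}\leq\binom{D'}{k-1},$$
and the right side counts the regular orbits on $[D']^{k-1}$. Map the orbit representatives $c_0$ into different regular orbits. Then write each $c$ as $c_0^\pi$ in one chosen way, and set $\phi(c):=\phi(c_0)^\pi$.

Now $(\phi(c_1),\ldots,\phi(c_\ell))$ has trivial stabiliser in $G^*$. It can be recorded by $t$ points of $\Gamma^\ell$ once $|T|^t\geq D'$. As $D\leq48|Q|^{1/k\ell}$ and $n=|T|^{(k-1)\ell}$, we can take $t\leq\log_n|Q|+O(1)$.
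\end{proof}

\begin{lemma}\label{lemma:almostsimple}
In case \textup{(b)}, suppose that $G$ does not have subset type. Then either $b(G)\leq\log_n|G|+O(1)$ and $\kappa(G)\leq n^{O(1)}$, or $G$ is a polar product and $\kappa(G)=|T|^\ell$.
\end{lemma}

\begin{proof}
Since $|G|\geq|T|^\ell|P|$, Lemma \ref{lemma:wreath} gives $b(G)\leq\log_n|G|+O(1)$ whenever
\begin{equation}\label{eq:local}
b(H)\leq\log|T|/\log|\Gamma|+O(1).
\end{equation}
If $b(H)=O(1)$, then also $\kappa(G)\leq|T|^\ell\leq n^{O(1)}$, and we are done. By \cite[Theorem 1.3]{LS99}, we may therefore assume that $T$ is alternating and acts on partitions, or that $T$ is classical and has a subspace action.

Suppose that $T=A_m$ acts on partitions into $s$ parts of equal size. Then $b(H)\leq\log_sm+O(1)$ by \cite{BCN,MoS}. As $|\Gamma|\leq s^m$, we obtain (\ref{eq:local}), and $\kappa(G)=1$.

In a subspace action, $\Gamma$ is an orbit of subspaces of $U$, or an orbit of incident or complementary pairs of subspaces of dimensions $k$ and $d-k$, or an orbit of quadratic forms as in (P3). Pairs occur only when $T=\PSL_d(q)$ and $H\not\leq\PGammaL_d(q)$. Passing to perpendicular spaces or annihilators, we may assume that the relevant dimension $k$ is at most $d/2$, with $k=1$ for quadratic forms. If $k>d/100$, then the order formulae give $|H|\leq|\Gamma|^{O(1)}$, so $b(H)=O(1)$. This also covers every action in bounded dimension.

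Let $k\leq d/100$. If $T=\PSL_d(q)$ acts on $k$-subspaces, then $H\leq\PGammaL_d(q)$. Hence $\kappa(G)=1$, and Lemma \ref{lemma:scalar} gives (\ref{eq:local}). In the other cases $\kappa(G)=|T|^\ell$ and $H$ is polar. Indeed, for pairs we replace the larger subspace by its annihilator. In the form case, a $T$-orbit of $k$-subspaces is a full isometry class by Witt's theorem, since the stabiliser of such a subspace in the isometry group covers the quotient of that group by $S$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
If $G=V:X$ is affine, then $b(G)=b(X)+1$ and $|G|=n|X|$, so (i) follows from Corollary \ref{cor:linear}. Otherwise (i) follows from (\ref{eq:trivial}), Lemmas \ref{lemma:diagonal} and \ref{lemma:almostsimple}, and Proposition \ref{prop:polar}.

For (ii), let $\Gamma$ be the set of $k$-subsets of $[m]$. The stabiliser in $S_m$ of a tuple of subsets is a Young subgroup, and the sign character sums to zero on it unless it is trivial. Hence the sum defining $\tau$ is $B_{S_m}(t)$, as in \cite{dV,MeS}. Since $|\Gamma|\geq5$,
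$$B_{S_m}(\tau+3)\geq125|G|^{1/\ell}\geq m!\,D(P),$$
so $b(G)\leq\tau+3$.

Conversely, let $b:=b(G)$. Then $B_{A_m}(b)^\ell\geq B_G(b)\geq|G|$. The stabiliser in $S_m$ of a base for $A_m$ is trivial or generated by a transposition, so one more point extends it to a base for $S_m$. Thus $B_{S_m}(b+1)\geq B_{A_m}(b)$, and $\tau\leq b+1$.
\end{proof}

\section{Bases of minimal size}\label{s:minimal}

For groups of subset type, we need to compare bases for $A_m$ and $S_m$ of the same length. The last step of the next proof is the usual way of balancing the degrees of a hypergraph (cf.\ \cite{dVR}).

\begin{lemma}\label{lemma:switch}
Let $\Gamma$ be the set of $k$-subsets of $[m]$, where $m\geq5$ and $1\leq k<m/2$. If $B_{S_m}(t)>0$, then $B_{A_m}(t)\leq|\Gamma|^{O(1)}B_{S_m}(t)$.
\end{lemma}

\begin{proof}
A random $k$-subset separates two given points with probability at least $2/m$. If $t>m^3$, then at least half of all tuples are therefore bases for $S_m$. So assume that $t\leq m^3$.

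View a tuple as an $m\times t$ matrix of zeros and ones with all column sums $k$. It is a base for $S_m$ if its rows are distinct, and for $A_m$ if at most one pair of rows is equal. Let $\lambda:=\lceil\log k\rceil+2$. We convert a matrix with one equal pair into a base for $S_m$ by changing $O(\lambda^2)$ entries.

First make the rows distinct by changing at most $\lambda$ entries in one of the equal rows. If $t\leq\lambda$, this is possible since $m\leq2^t$. Otherwise, set the first entry to $1$ and vary the next $\lambda-1$ entries. This gives more than $k$ vectors, so one of them is not a row. The column sums are now at most $k+1$, and the total weight is within $\lambda$ of $kt$. From now on we keep the rows distinct.

While the total weight exceeds $kt$, change a $1$ to a $0$ if possible. If this is impossible, then the set of rows is closed downwards, so a row of weight $w$ forces a column sum of at least $2^{w-1}$. The first time this happens, all rows therefore have weight at most $\lambda$. Since $B_{S_m}(t)>0$, some $m$ distinct vectors have smaller total weight than our rows, so we can replace a row by a lighter vector. This changes at most $2\lambda$ entries and keeps all weights at most $\lambda$. After at most $\lambda$ steps, the total weight lies between $kt-\lambda$ and $kt$.

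While the total weight is less than $kt$, change a $0$ to a $1$. This is possible, for a set of rows that is closed upwards has all column sums at least $m/2>k$.

The total weight is now $kt$, and the column sums differ from $k$ by $O(\lambda^2)$ in total. Suppose that one column has sum above $k$ and another has sum below $k$. More rows read $(1,0)$ than $(0,1)$ in these columns, so one of them can be switched to $(0,1)$ without repeating a row. After $O(\lambda^2)$ such switches, we have a base for $S_m$.

It follows that $B_{A_m}(t)\leq m^{O(\lambda^2)}B_{S_m}(t)$. If $k\leq\sqrt m$, then $|\Gamma|\geq m^{k/2}$, and otherwise $|\Gamma|\geq2^{\sqrt m}$. In both cases $m^{\lambda^2}\leq|\Gamma|^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:count}$]
(i) If $b\leq\log_n|G|+O(1)$, then (\ref{eq:trivial}) suffices. Otherwise, by Proposition \ref{prop:affine} and Lemmas \ref{lemma:diagonal} and \ref{lemma:almostsimple}, either $G$ is a polar product, or $G=V:X$ with $X$ a polar product. In the latter case $B_G(b)=nB_X(b-1)$. Now apply Proposition \ref{prop:polar}.

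(ii) Let $(v_1,\ldots,v_\ell)$ be a base of length $b$, and let $K_j$ be the stabiliser of $v_j$ in $S_m$. If $K_j$ is generated by a transposition, then by symmetry at least $B_{A_m}(b)/m^2$ tuples have stabiliser contained in $K_j$. If $K_j=1$, then at least $|\Gamma|^{-O(1)}B_{A_m}(b)$ tuples do, by Lemma \ref{lemma:switch}. Since $B_E(b)=B_{A_m}(b)^\ell$, the result follows from Lemma \ref{lemma:many} with $u=m^2$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:algorithm}$]
Pointwise stabilisers can be computed in polynomial time \cite{Ser}, so we can test whether a tuple is a base. Let $C$ be a sufficiently large absolute constant. For each $t\leq n$, we test $n^{C+1}$ random tuples of length $t$. We return the shortest base found, or the tuple of all points if none is found. If each sample of length $b(G)$ is a base with probability at least $n^{-C}$, then the failure probability is at most $e^{-n}$.

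By Theorem \ref{thm:count}(i), uniform sampling suffices unless $G$ has subset type. It also suffices in subset type when $|A_m|\leq|\Gamma|^8$, for then $b(G)\leq\log_n|G|+O(1)$ by Theorem \ref{thm:known}(iii) and Lemma \ref{lemma:wreath}. In the remaining case, Theorem \ref{thm:count}(ii) shows that it is enough to sample uniformly from the bases for $A_m^\ell$.

This case can be recognised in polynomial time. We compute the socle and its simple factors \cite{Ser}. The $j$th copy of $\Gamma$ is the set of orbits of the product of all factors but the $j$th. Given a simple permutation group of degree $|\Gamma|$ and order greater than $|\Gamma|^8$, an algorithm of Kantor \cite{Kan} identifies it and, if it is $A_m$, constructs its action on $[m]$. Each point of $\Gamma$ then corresponds to the shorter orbit of its stabiliser on $[m]$.

It remains to sample a base of length $t$ for $A_m$ on $\Gamma$. The number of ways to complete a partial tuple to such a base depends only on its length and on the multiset of orbit lengths on $[m]$ of its stabiliser in $S_m$. At most one of these lengths exceeds $k$, so at most $\binom{m+k}{k}\leq|\Gamma|^2$ multisets occur. These numbers can therefore be tabulated in polynomial time by backward recursion on the length. We skip any $t$ for which there is no base. Otherwise we choose the entries one at a time, with probabilities proportional to the numbers of completions.
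\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BC} {\sc Bailey, R.~F., and Cameron, P.~J.} Base size, metric dimension and other invariants of groups and graphs. {\em Bull. London Math. Soc. 43} (2011), 209--242.

\bibitem{BCN} {\sc Benbenishty, C., Cohen, J.~A., and Niemeyer, A.~C.} The minimum length of a base for the symmetric group acting on partitions. {\em European J. Combin. 28} (2007), 1575--1581.

\bibitem{Bla} {\sc Blaha, K.~D.} Minimum bases for permutation groups: the greedy approximation. {\em J. Algorithms 13} (1992), 297--306.

\bibitem{BS} {\sc Burness, T.~C., and Seress, \'A.} On Pyber's base size conjecture. {\em Trans. Amer. Math. Soc. 367} (2015), 5633--5651.

\bibitem{Cam} {\sc Cameron, P.~J.} {\em Permutation groups}. Cambridge University Press, 1999.

\bibitem{dV} {\sc del Valle, C.} A character theoretic formula for base size. {\em Arch. Math. 124} (2025).

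\bibitem{dVR} {\sc del Valle, C., and Roney-Dougal, C.~M.} The base size of the symmetric group acting on subsets. {\em Algebr. Comb. 7} (2024), 959--967.

\bibitem{dVR2} {\sc del Valle, C., and Roney-Dougal, C.~M.} On Cameron's Greedy Conjecture. arXiv:2503.23964.

\bibitem{DM} {\sc Dixon, J.~D., and Mortimer, B.} {\em Permutation groups}. Springer, 1996.

\bibitem{DHM} {\sc Duyan, H., Halasi, Z., and Mar\'oti, A.} A proof of Pyber's base size conjecture. {\em Adv. Math. 331} (2018), 720--747.

\bibitem{Faw13} {\sc Fawcett, J.~B.} The base size of a primitive diagonal group. {\em J. Algebra 375} (2013), 302--321.

\bibitem{Faw22} {\sc Fawcett, J.~B.} Bases of twisted wreath products. {\em J. Algebra 607} (2022), 247--271.

\bibitem{FP} {\sc Fawcett, J.~B., and Praeger, C.~E.} Base sizes of imprimitive linear groups and orbits of general linear groups on spanning tuples. {\em Arch. Math. 106} (2016), 305--314.

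\bibitem{HLM} {\sc Halasi, Z., Liebeck, M.~W., and Mar\'oti, A.} Base sizes of primitive groups: bounds with explicit constants. {\em J. Algebra 521} (2019), 16--43.

\bibitem{HR} {\sc Huang, H.~Y., and Roney-Dougal, C.~M.} Greedy bases and relational complexity of diagonal type groups. arXiv:2605.16032.

\bibitem{Kan} {\sc Kantor, W.~M.} Sylow's theorem in polynomial time. {\em J. Comput. System Sci. 30} (1985), 359--394.

\bibitem{KL} {\sc Kleidman, P., and Liebeck, M.} {\em The subgroup structure of the finite classical groups}. Cambridge University Press, 1990.

\bibitem{LL} {\sc Lee, M., and Liebeck, M.~W.} Bases for quasisimple linear groups. {\em Algebra Number Theory 12} (2018), 1537--1557.

\bibitem{LPS} {\sc Liebeck, M.~W., Praeger, C.~E., and Saxl, J.} On the O'Nan--Scott theorem for finite primitive permutation groups. {\em J. Austral. Math. Soc. Ser. A 44} (1988), 389--396.

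\bibitem{LS99} {\sc Liebeck, M.~W., and Shalev, A.} Simple groups, permutation groups, and probability. {\em J. Amer. Math. Soc. 12} (1999), 497--520.

\bibitem{LS02} {\sc Liebeck, M.~W., and Shalev, A.} Bases of primitive linear groups. {\em J. Algebra 252} (2002), 95--113.

\bibitem{LS14} {\sc Liebeck, M.~W., and Shalev, A.} Bases of primitive linear groups II. {\em J. Algebra 403} (2014), 223--228.

\bibitem{MeS} {\sc Mecenero, G., and Spiga, P.} A formula for the base size of the symmetric group in its action on subsets. {\em Australas. J. Combin. 88} (2024), 244--255.

\bibitem{MoS} {\sc Morris, J., and Spiga, P.} On the base size of the symmetric and the alternating group acting on partitions. {\em J. Algebra 587} (2021), 569--593.

\bibitem{PS} {\sc Praeger, C.~E., and Saxl, J.} On the orders of primitive permutation groups. {\em Bull. London Math. Soc. 12} (1980), 303--307.

\bibitem{Pyb} {\sc Pyber, L.} Asymptotic results for permutation groups. {\em DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 11} (1993), 197--219.

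\bibitem{Ser} {\sc Seress, \'A.} {\em Permutation group algorithms}. Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
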